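\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{DEF}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[Optimal Regularity For The Biharmonic Obstacle Problem]{Optimal Regularity For The Biharmonic Obstacle Problem And Its Higher Order Analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the obstacle problem for $\Delta^2$ have bounded second derivatives (Frehse, 1973), and in the plane these derivatives are continuous (Caffarelli and Friedman, 1979). We show that continuity fails in every dimension $n\geq3$, even when the obstacle is zero. More generally, for $(-\Delta)^s$ with $1<s<1+n/2$, all solutions with smooth obstacles are $C^2$ if and only if $n<2s-1$. We characterize the points of discontinuity by the rank of the Hessian and find the sharp bound on their dimension. The proofs rest on the description, due to Guillen and Schwab, of the Hessian of a Riesz potential by a matrix valued operator with nonnegative kernel.
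\end{abstract}

\keywords{Biharmonic Operator, Obstacle Problems, Riesz Potentials, Optimal Regularity}
\subjclass[2020]{35R35, 35J30, 31B30, 35R11}
\maketitle

\section{Introduction}\label{sec:Intro}

A thin elastic plate is held along its edge and pressed from below by a rigid obstacle, $\psi$. In the standard model, posed in a domain $\Omega\subset\R^n$, the position of the plate is the function $u$ which minimizes
\begin{equation}\label{eq:Plate}
\int_\Omega|D^2w|^2dx\quad\text{among all }w\geq\psi\text{ with }w-g\in H^2_0(\Omega).
\end{equation}
Then $\Delta^2u$ is a nonnegative measure, the reaction of the obstacle, and it is carried by the contact set $\{u=\psi\}$. The second derivatives of $u$ are the curvatures of the plate, and we would like to know how they behave.

\begin{question}\label{Ques:Basic}
If the obstacle is smooth, must the minimizer of \eqref{eq:Plate} belong to $C^2(\Omega)$?
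\end{question}

For a membrane the answer is no, because $\Delta u$ jumps across the free boundary. For a plate such a jump cannot occur, since $\Delta^2u$ is a measure. Frehse \cite{Fr73} proved that $D^2u$ is locally bounded in every dimension, and Caffarelli and Friedman \cite{CF79} answered Question \ref{Ques:Basic} affirmatively for $n=2$. For $n\geq3$ we are aware of neither a proof of continuity nor a counterexample.

Our main result is that the answer is negative for all $n\geq3$. It is negative even for the zero obstacle, and the same holds for polyharmonic operators.

\begin{thm}\label{thm:Main}
Let $m\geq2$ be an integer and $n\geq2m-1$. There are a ball $B\subset\R^n$ centered at the origin and a nonnegative $u\in H^m(B)$ which minimizes
\[
\int_B|D^mw|^2dx\quad\text{among all }w\geq0\text{ with }w-u\in H^m_0(B),
\]
and whose Laplacian is discontinuous at the origin. If $n=2m-1$ (for instance $m=2$ and $n=3$), then $u$ is positive and real analytic near $\partial B$.
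\end{thm}

The threshold $2m-1$ is best understood by letting the order vary. Throughout the paper,
\[
1<s<1+\frac n2,\qquad \gamma:=n+2-2s\in(0,n),\qquad k:=\lfloor\gamma\rfloor,
\]
and
\[
K(x):=\frac{|x|^{2-\gamma}}{\gamma-2}\ \ \text{if }\gamma\neq2,\qquad K(x):=-\log|x|\ \ \text{if }\gamma=2 .
\]
This kernel is a positive multiple of a fundamental solution of $(-\Delta)^s$. Note that $n\geq2s-1$ is the same as $\gamma\geq1$.

\begin{DEF}\label{def:Solution}
Let $\psi\in C^2(\Omega)$, and let $\mu$ be a nonnegative Radon measure on $\Omega$. A function $u:\Omega\to(-\infty,+\infty]$ is a \emph{solution with reaction} $\mu$ if
\begin{itemize}
\item[(i)] in each ball $B\subset\subset\Omega$, $u$ is the sum of a smooth function and $K*\mu_B$, where $\mu_B$ is the restriction of $\mu$ to $B$;
\item[(ii)] $u\geq\psi$ in $\Omega$, and $u=\psi$ on $\supp\mu$.
\end{itemize}
\end{DEF}

For integer $s$ this covers the minimizers considered above (Lemma \ref{lem:Variational}). The next theorem says exactly where a solution fails to be $C^2$.

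\begin{thm}\label{thm:Structure}
Let $u$ be a solution. Then $u\in C^{1,1}_{loc}(\Omega)$, and $\nabla u$ is differentiable at every point. The functions $D^2u$ and $\Delta u$ have the same set of discontinuity points, namely
\begin{equation}\label{eq:Sigma}
\Sigma:=\{x\in\supp\mu\ :\ \dim\ker D^2(u-\psi)(x)\leq\gamma\}.
\end{equation}
This set is covered by countably many $k$-dimensional Lipschitz graphs, and $\mu(\Sigma)=0$. If $n<2s-1$, then $\Sigma$ is empty and $u\in C^2(\Omega)$.
\end{thm}

Both the dimension $k$ and the class $C^2$ are optimal.

\begin{thm}\label{thm:Sharp}
There are solutions $u=K*\mu$ in $\R^n$, with $\mu$ compactly supported and $\psi\in C^\infty(\R^n)$, of each of the following kinds.
\begin{itemize}
\item[(i)] If $n\geq2s-1$, then $\Sigma$ can be made to contain any given nonempty, compact, nowhere dense subset of a $k$-dimensional subspace. In particular $\mathcal H^k(\Sigma)$ can be positive.
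\item[(ii)] For any $n$ and any modulus of continuity $\omega$, it can be arranged that no multiple of $\omega$ is a modulus for $\Delta u$ near the origin.
\end{itemize}
\end{thm}

Some comments will help to place these statements.

\begin{rem}
For the plate, $\gamma=n-2$. Thus $D^2u$ is discontinuous precisely at the points of $\supp\mu$ where $D^2(u-\psi)$ has rank two or more. In $\R^3$ these points lie on curves, and they may have positive length.
\end{rem}

\begin{rem}
The $C^{1,1}$ bound in Theorem \ref{thm:Structure} is not new; see \cite{Fr73,CF79,Sch84,DHP23}. We include its short proof because the rest of the argument needs the formula behind it. For $s>1+n/2$ the fundamental solution is itself $C^2$ and there is nothing to study. The endpoint $s=1+n/2$ is the situation of the planar theorem of \cite{CF79}.
\end{rem}

Our main tool comes from the work of Guillen and Schwab \cite{GS12} on Aleksandrov-Bakelman-Pucci estimates for nonlocal equations. They write the Hessian of a Riesz potential in terms of one matrix valued operator with a nonnegative kernel. This tells them which second order operators, applied to the potential, become monotone operators of fractional order. We ask the same question in the range of exponents belonging to $(-\Delta)^s$ with $s>1$. It turns out that the Laplacian along a subspace is such an operator exactly when the subspace has dimension at least $\gamma$. The strict inequality gives continuity in Theorem \ref{thm:Structure}. The case of equality gives the example in Theorem \ref{thm:Main}.

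The paper is organized as follows. Section \ref{sec:Background} contains the history and a sketch of the proofs. Section \ref{sec:Potential} establishes the pointwise formula for $D^2u$, and Section \ref{sec:Hessian} uses it to prove Theorem \ref{thm:Structure}. In Section \ref{sec:Cusp} we solve an auxiliary obstacle problem on a cusp, and in Section \ref{sec:Proof} we deduce Theorem \ref{thm:Main}. Theorem \ref{thm:Sharp} is proved in Section \ref{sec:Smooth}. Section \ref{sec:Applications} lists consequences and open problems, and the Appendix connects Definition \ref{def:Solution} with minimizers.

\section{Background and Main Ideas}\label{sec:Background}

\subsection{Historical Background}
For the obstacle problem of order $2s\leq2$ the optimal regularity is known. It is $C^{1,1}$ for the membrane (see \cite{Fri82}) and $C^{1,s}$ for the fractional Laplacian \cite{Si07,CSS08}. For the plate, Frehse proved that $u\in H^3_{loc}$ in \cite{Fr71} and that $u\in C^{1,1}_{loc}$ in \cite{Fr73}. Caffarelli and Friedman \cite{CF79} approached the problem through potential theory. They proved $C^2$ regularity in the plane, and showed that it comes with no a priori modulus of continuity; Theorem \ref{thm:Sharp}(ii) is a statement of the same type. Schild \cite{Sch84} extended the $C^{1,1}$ bound to polyharmonic operators and thin obstacles, and Danielli, Haj Ali and Petrosyan \cite{DHP23} proved it for $(-\Delta)^s$ with $1<s<2$. Aleksanyan \cite{Al19} studied the free boundary for the plate with zero obstacle under a flatness assumption. The problem with two obstacles, where the reaction changes sign, is treated in \cite{CFT82}.

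Sign properties of the second derivatives of the fundamental solution are already used in \cite{Fr73,CF79,Sch84} to bound the Hessian. The form of this idea that we follow is that of \cite[Section 5]{GS12}. It has since been used for $W^{\sigma,p}$ estimates in \cite{Ki22}, and the same formula for the Hessian appears in the study of nonlocal porous media \cite{CHSV15}.

\subsection{Another Motivation: Equilibrium Measures}
Let $V$ be a smooth confining field, and let $\mu$ minimize
\[
\iint K(x-y)\,d\mu(x)d\mu(y)+2\int V\,d\mu
\]
among probability measures. Then $K*\mu$ is a solution, with obstacle $c-V$ for some constant $c$. The range $s>1$ consists of the repulsive kernels which are milder than the Coulomb kernel. Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR13} showed that the support of $\mu$ then has dimension at least $\gamma$, by means of a bound like Lemma \ref{lem:Trace} below. Theorem \ref{thm:Structure} adds that the effective potential $K*\mu+V$ is flat to second order in at least $k+1$ directions at $\mu$-almost every point. The exceptional points of the support are exactly the discontinuities of its Hessian.

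\subsection{Failure of The Planar Argument}
For the plate in $\R^2$, the unbounded part of the Hessian of the fundamental solution is $\log|x|$ times the identity. A concentration of $\mu$ therefore lowers all the eigenvalues of $D^2u$ by the same amount. At a non-isolated contact point one eigenvalue of $D^2(u-\psi)$ is already zero, so there is no room for this to happen.

In $\R^3$ we have $K=-|x|$, and $D^2K(x)$ vanishes in the direction of $x$. Mass which concentrates along a line lowers the two transversal eigenvalues and leaves the third alone. The contact set can therefore have a spine, as in Lebesgue's example of an irregular boundary point (see \cite{La72}). No homogeneous solution exhibits this behavior, since every solution has a quadratic Taylor polynomial at every point.

\subsection{Main Ideas and Sketch of The Proof}
For a nonnegative measure $\nu$ we set
\begin{equation}\label{eq:hN}
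h(\nu,x):=\int\frac{(x-y)\otimes(x-y)}{|x-y|^{\gamma+2}}\,d\nu(y),\qquad N(\nu,x):=\int\frac{d\nu(y)}{|x-y|^{\gamma}} .
\end{equation}
The kernel of $h$ is that of the operator $h_\sigma$ in \cite{GS12}, taken at the negative order $\sigma=2-2s$. We have $h\geq0$, $\Tr h=N$, and
\begin{equation}\label{eq:Hessian}
D^2(K*\nu)=\gamma\,h(\nu,\cdot)-N(\nu,\cdot)\,\Id .
\end{equation}

Three observations give Theorem \ref{thm:Structure}. First, at contact points $D^2(u-\psi)\geq0$, and this bounds $N$. Second, along a sequence of points $h$ can only jump upward, and \eqref{eq:Hessian} shows that such a jump lowers the trace of the Hessian on each subspace of dimension larger than $\gamma$. So the Hessian is continuous wherever it has a large kernel. Third, the contact points with a small kernel lie on graphs which are too thin to carry $\mu$. If the Hessian were continuous at one of them, then all nearby contact points would be of the same kind, and $\mu$ would vanish nearby.

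To prove Theorem \ref{thm:Main} we need a point of $\supp\mu$ at which the transversal Hessian is still positive. We take $\gamma=1$ and write $x=(x',t)$. The aim is a reaction which resembles the measure $t^2dt$ on the axis. To obtain it we impose the obstacle only on a thin double cusp, and we tune one parameter so that $u_{tt}(0)=0$. By \eqref{eq:Hessian} the kernel of $-\partial_{tt}$ is $|y'|^2/|y|^3$. This is continuous on the cusp, so the tuning follows from the intermediate value theorem. Then we show that the obstacle is respected outside the cusp as well.

\subsection{Notation}
\begin{enumerate}
\item $\avg_S f$ is the mean of $f$ over a ball or a sphere $S$, and $\mathcal H^d$ is Hausdorff measure.
\item For a solution $u$ we write $v:=u-\psi$.
\item $\Pi_E$ is the orthogonal projection on a subspace $E$, and $\Delta_Ef:=\Tr(\Pi_ED^2f)$.
\item The derivatives of $K$, both pointwise and as distributions, are
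\[
\nabla K=-\frac{x}{|x|^\gamma},\qquad D^2K=\gamma\frac{x\otimes x}{|x|^{\gamma+2}}-\frac{\Id}{|x|^\gamma},\qquad \Delta K=-\frac{n-\gamma}{|x|^\gamma}.
\]
In particular $K*\nu$ is superharmonic, and equals at each point the limit of its means over small balls.
\end{enumerate}

\section{The Potential of The Reaction}\label{sec:Potential}

In this section we justify \eqref{eq:Hessian} at every point. We start with an elementary inequality. If $x^*$ is a point of $\supp\nu$ nearest to $x$, then $|x^*-y|\leq2|x-y|$ for all $y\in\supp\nu$. Hence
\begin{equation}\label{eq:Nearest}
N(\nu,x)\leq2^\gamma N(\nu,x^*).
\end{equation}

\begin{lem}[Bound on The Trace]\label{lem:Trace}
If $u$ is a solution and $B\subset\subset\Omega$ is a ball, then $N(\mu_B,\cdot)$ is bounded on $\R^n$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Trace}]
Take a ball $B'$ with $B\subset\subset B'\subset\subset\Omega$, and put $\nu=\mu_{B'}$. In $B'$ we have $v=K*\nu+f$ with $f\in C^2(B')$. Let $x\in\overline B\cap\supp\mu$. Then $K*\nu(x)$ is finite. Applying the divergence theorem to $K(\cdot-y)$ and integrating in $y$ gives
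\[
\avg_{\partial B_r(x)}K*\nu-K*\nu(x)=-\frac{n-\gamma}{n}\int_0^r\varrho\,\avg_{B_\varrho(x)}N(\nu,\cdot)\,d\varrho .
\]
Since $v\geq0=v(x)$, the left hand side is at least $-\frac{r^2}{2n}\Delta f(x)+o(r^2)$. The function $N(\nu,\cdot)$ is lower semicontinuous, so letting $r\to0$ we find
\[
(n-\gamma)N(\nu,x)\leq\Delta f(x).
\]
Thus $N(\mu_B,\cdot)\leq N(\nu,\cdot)$ is bounded on $\supp\mu_B$, and \eqref{eq:Nearest} extends the bound to $\R^n$.
\end{proof}

A measure $\nu$ with $N(\nu,\cdot)$ bounded has no atoms, and at every point
\begin{equation}\label{eq:Density}
\nu(B_r(x))\leq r^\gamma\int_{B_r(x)}\frac{d\nu(y)}{|x-y|^\gamma}=o(r^\gamma)\quad\text{as }r\to0 .
\end{equation}

\begin{lem}[Derivatives of The Potential]\label{lem:Derivatives}
Let $\nu\geq0$ be a finite measure with compact support, and assume that $N(\nu,\cdot)$ is bounded. Then $K*\nu\in C^{1,1}_{loc}(\R^n)$, its gradient is differentiable everywhere, and \eqref{eq:Hessian} holds at every point.
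\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Derivatives}]
The distributional Hessian of $K*\nu$ is bounded by $CN(\nu,\cdot)$, which gives the first claim. For every $x$ and $\delta>0$ we have
\begin{equation}\label{eq:Tail}
\int_{B_\delta(x)}|x-y|^{1-\gamma}d\nu(y)\leq\delta\sup N(\nu,\cdot).
\end{equation}
Hence $\int\nabla K(x-y)\,d\nu(y)$ is continuous in $x$, and it equals $\nabla(K*\nu)(x)$ everywhere.

Fix $x_0$, let $r=|x-x_0|$, and put
\[
R(y):=\nabla K(x-y)-\nabla K(x_0-y)-D^2K(x_0-y)(x-x_0).
\]
We must show that $\int|R|\,d\nu=o(r)$. If $|y-x_0|\geq2r$, then $|R(y)|\leq Cr^2|y-x_0|^{-\gamma-1}$. The contribution of these points is at most
\[
Cr\int\min\Big\{1,\frac r{|y-x_0|}\Big\}\frac{d\nu(y)}{|y-x_0|^\gamma}=o(r),
\]
by dominated convergence. If $|y-x_0|<2r$, then
\[
|R(y)|\leq|x-y|^{1-\gamma}+Cr|x_0-y|^{-\gamma}.
\]
The last term contributes $o(r)$. For the other one, fix $\eta\in(0,1)$ and treat the ball $B_{\eta r}(x)$ by \eqref{eq:Tail}. This gives the bound
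\[
\eta r\sup N(\nu,\cdot)+C_\eta r^{1-\gamma}\nu(B_{2r}(x_0)).
\]
The second summand is $o(r)$ by \eqref{eq:Density}, and $\eta$ is arbitrary.
\end{proof}

\section{$D^2u$ as an Integral Operator on $\mu$}\label{sec:Hessian}

Let $u$ be a solution. We fix a ball $B\subset\subset\Omega$ and abbreviate $h=h(\mu_B,\cdot)$ and $N=N(\mu_B,\cdot)$. By Section \ref{sec:Potential},
\begin{equation}\label{eq:D2v}
D^2v=D^2f+\gamma h-N\,\Id\quad\text{everywhere in }B,
\end{equation}
with $f\in C^2(B)$. At each point of $\supp\mu$ we have $v=0$, $\nabla v=0$ and $D^2v\geq0$.

Taking the trace of \eqref{eq:D2v} on a subspace $E$ gives
\begin{equation}\label{eq:Partial}
\Delta_Ev=\Delta_Ef-\Tr(A_Eh),\qquad A_E:=(\dim E)\,\Id-\gamma\,\Pi_E .
\end{equation}
This is our version of the change of coefficient matrix in \cite[Section 5]{GS12}. The matrix $A_E$ is positive definite if and only if $\dim E>\gamma$.

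\begin{lem}[The Jumps of $h$ Are Nonnegative]\label{lem:Jump}
If $x_j\to x_0$ and $h(x_j)\to h(x_0)+h_0$, then $h_0\geq0$. Consequently $h$ is continuous at $x_0$ if and only if $N$ is.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Jump}]
For a vector $e$, the kernel of $e\cdot h(x)e$ is nonnegative and continuous off the diagonal, and $\mu$ has no atoms. Fatou's lemma gives $e\cdot h_0e\geq0$. The second claim follows because $h$ is bounded, $N=\Tr h$, and a nonnegative matrix with zero trace vanishes.
\end{proof}

The next lemma is a pointwise form of the continuity principle of Evans and Vasilesco (see \cite{La72}).

\begin{lem}[Jumps Are Seen on The Support]\label{lem:Support}
Let $x_0\in B\cap\supp\mu$. If $N$ is discontinuous at $x_0$, then there are $x_j\in\supp\mu$ with $x_j\to x_0$ and $\lim N(x_j)>N(x_0)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Support}]
Since $N$ is lower semicontinuous, $\delta:=\limsup_{x\to x_0}N(x)-N(x_0)$ is positive. For small $r$, let $\nu_r$ be the restriction of $\mu$ to $B_r(x_0)$. The function $N(\mu_B-\nu_r,\cdot)$ is continuous at $x_0$, so
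\[
\limsup_{x\to x_0}N(\nu_r,x)\geq\delta .
\]
A point $x^*$ of $\supp\nu_r$ nearest to $x$ tends to $x_0$ when $x$ does. Therefore \eqref{eq:Nearest} gives
\[
\limsup_{\supp\mu\,\ni\,x\to x_0}N(x)\geq N(\mu_B-\nu_r,x_0)+2^{-\gamma}\delta .
\]
As $r\to0$, the right hand side tends to $N(x_0)+2^{-\gamma}\delta$.
\end{proof}

\begin{lem}[Size of $\Sigma$]\label{lem:Size}
The set $\Sigma$ in \eqref{eq:Sigma} is covered by countably many $k$-dimensional Lipschitz graphs, and $\mu(\Sigma)=0$. It is empty if $\gamma<1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Size}]
Let $x\in\supp\mu$. Since $v$ vanishes on $\supp\mu$, its Taylor expansion at $x$ shows that
\begin{equation}\label{eq:Cone}
\dist\big(y-x,\ker D^2v(x)\big)=o(|y-x|)\quad\text{as }\supp\mu\ni y\to x .
\end{equation}
There are no atoms, so $x$ is not isolated in $\supp\mu$. Hence $\ker D^2v(x)\neq\{0\}$, and $\Sigma$ is empty when $\gamma<1$.

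Now let $\gamma\geq1$, and let $\{E_i\}$ be a countable dense family of $k$-dimensional subspaces. Denote by $\Sigma_{ij}$ the set of those $x\in\Sigma$ for which
\[
|\Pi_{E_i^\perp}(y-x)|\leq|\Pi_{E_i}(y-x)|\quad\text{for all }y\in\Sigma\cap B_{1/j}(x).
\]
By \eqref{eq:Cone} these sets cover $\Sigma$. Each subset of $\Sigma_{ij}$ with diameter less than $1/j$ lies in a Lipschitz graph over $E_i$. Since $k\leq\gamma$, bounded pieces of such graphs have finite $\mathcal H^\gamma$ measure. By \eqref{eq:Density} and the comparison of measures through their upper densities \cite[Theorem 6.9]{Ma95}, these pieces are $\mu$-null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Structure}]
The differentiability statements follow from Lemmas \ref{lem:Trace} and \ref{lem:Derivatives}, and the size of $\Sigma$ is given by Lemma \ref{lem:Size}. By \eqref{eq:D2v} and Lemma \ref{lem:Jump}, each of $D^2u$ and $\Delta u$ is continuous at a point of $B$ if and only if $N$ is. Outside $\supp\mu$ the function $u$ is smooth. It remains to consider $x_0\in B\cap\supp\mu$. Let $E=\ker D^2v(x_0)$.

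Suppose that $\dim E>\gamma$ and that $N$ is discontinuous at $x_0$. By Lemmas \ref{lem:Support} and \ref{lem:Jump}, there are $x_j\in\supp\mu$ with $x_j\to x_0$ and
\[
h(x_j)\to h(x_0)+h_0,\qquad h_0\geq0,\quad h_0\neq0 .
\]
Since $\Delta_Ev(x_0)=0$ and $A_E$ is positive definite, \eqref{eq:Partial} gives
\[
0\leq\Delta_Ev(x_j)\to-\Tr(A_Eh_0)<0,
\]
which is absurd. So $D^2u$ is continuous outside $\Sigma$.

Suppose instead that $\dim E\leq\gamma$ and that $D^2u$ is continuous at $x_0$. The rank of a matrix cannot decrease under small perturbations, so $\supp\mu\cap B_r(x_0)\subset\Sigma$ for some $r>0$. Then $\mu(B_r(x_0))=0$ by Lemma \ref{lem:Size}, contrary to $x_0\in\supp\mu$. So $D^2u$ is discontinuous at every point of $\Sigma$.
\end{proof}

\section{The Obstacle Problem on a Cusp}\label{sec:Cusp}

In this section and the next, $n\geq2$ and $s=(n+1)/2$. Thus $\gamma=1$ and $K(x)=-|x|$. We write $x=(x',t)$ and $y=(y',\tau)$, with $x',y'\in\R^{n-1}$. Constants $C$, including those implicit in $O(\cdot)$, depend only on $n$. We let $\ell\in(0,\frac14)$ be a small number, depending only on $n$.

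We will use the double cusp
\[
Z:=\{(x',t)\ :\ |t|\leq2\ell,\ |x'|\leq|t|^{5/2}\}
\]
and the polynomials
\begin{equation}\label{eq:b}
b_\ep(x):=\frac12|x'|^2+\frac\ep2t^2+\frac16t^4-\frac{t^2|x'|^2}{2(n-1)},\qquad\ep\geq0 .
\end{equation}
Since $\Delta^2t^4=24$ and $\Delta^2(t^2|x'|^2)=8(n-1)$, we have $\Delta^2b_\ep=0$.

\begin{DEF}\label{def:Mu}
Let $\mu_\ep$ be the minimizer of
\[
-\frac12\iint|x-y|\,d\mu(x)d\mu(y)+\int b_\ep\,d\mu
\]
among nonnegative measures on $Z$ with total mass $\frac23\ell^3$.
\end{DEF}

The functional is weakly continuous, so a minimizer exists. The Fourier transform of $-|x|$ is a positive multiple of $|\xi|^{-n-1}$ away from the origin. It follows in the classical way that the functional is strictly convex on measures of a fixed mass, so the minimizer is unique. Uniqueness implies that $\mu_\ep$ depends weakly continuously on $\ep$. It also implies that $\mu_\ep$ is invariant under each of the reflections $y'\mapsto-y'$ and $\tau\mapsto-\tau$.

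\begin{lem}[Choice of The Parameter]\label{lem:Parameter}
There is $\ep\geq0$ such that
\begin{equation}\label{eq:Tuning}
\ep=\int\frac{|y'|^2}{|y|^3}\,d\mu_\ep(y),
\end{equation}
where the integrand is taken to be $0$ at the origin.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Parameter}]
On $Z$ the integrand lies between $0$ and $\tau^2$, so it is continuous there. The right hand side of \eqref{eq:Tuning} is then a bounded, continuous, nonnegative function of $\ep\in[0,\infty)$. Such a function has a fixed point.
\end{proof}

We fix this $\ep$ and write $\mu=\mu_\ep$ and $b=b_\ep$. Varying $\mu$ in the direction of Dirac masses shows that, for a suitable constant $c$, the function
\begin{equation}\label{eq:u}
u(x):=b(x)-\int|x-y|\,d\mu(y)-c
\end{equation}
satisfies
\begin{equation}\label{eq:Frostman}
u\geq0\ \text{ on }Z,\qquad u=0\ \text{ on }\supp\mu .
\end{equation}
To describe the distribution of $\mu$ along the axis, we put
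\[
M(r):=\mu(\{|\tau|\leq r\}),\qquad\Phi(t):=\int_0^{|t|}M(r)\,dr .
\]
For the model measure $\tau^2d\tau$ on $[-\ell,\ell]$, and for $|t|\leq\ell$, one would have $\Phi(t)=t^4/6$.

\begin{lem}[Reduction to The Axis]\label{lem:Axis}
For every $x=(x',t)\in Z$,
\[
\Big|u(x)-u(0)-\frac{t^4}6+\Phi(t)\Big|\leq C\ell\,t^4+C|t|^{5/2}M(2|t|).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Axis}]
We may assume that $t\neq0$. We say that $y\in Z$ is \emph{near} if $|\tau|<2|t|$, and \emph{far} otherwise.

We first compare $u(x)$ with $u(0,t)$. We have $b(x)-b(0,t)=O(|x'|^2)=O(\ell t^4)$. By the symmetry of $\mu$ in $y'$, the integral terms in \eqref{eq:u} differ by the integral of
\[
\tfrac12|(x',t)-y|+\tfrac12|(-x',t)-y|-|(0,t)-y| .
\]
This quantity is nonnegative and at most $|x'|\leq|t|^{5/2}$. For far $y$ it is also at most $C|x'|^2/|\tau|\leq Ct^4$, because the Hessian of $|\cdot-y|$ is bounded by $2/|\tau|$ on the segment involved. The total mass is less than $\ell$, so $u(x)-u(0,t)$ obeys the bound in the statement.

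Next we compare $u(0,t)$ with $u(0)$. Let
\[
g(t,y):=\sqrt{|y'|^2+(t-\tau)^2}-|t-\tau| .
\]
Since $\mu$ is even in $\tau$,
\[
\int\big(|t-\tau|-|\tau|\big)\,d\mu=\int\big(|t|-|\tau|\big)_+\,d\mu=\Phi(t).
\]
Using evenness again, together with \eqref{eq:Tuning}, we obtain
\[
u(0,t)-u(0)-\frac{t^4}6+\Phi(t)=-\int\Big[\frac{g(t,y)+g(-t,y)}2-g(0,y)-\frac{t^2}2\frac{|y'|^2}{|y|^3}\Big]d\mu(y).
\]
For near $y$ we use $0\leq g\leq|y'|\leq C|t|^{5/2}$ and $|y'|^2/|y|^3\leq\tau^2\leq4t^2$. The bracket is then $O(|t|^{5/2})$. For far $y$, the function $g(\cdot,y)$ is smooth on $[-|t|,|t|]$, and for $\theta$ in this interval
\[
\partial_\theta^2g(\theta,y)=\frac{|y'|^2}{(|y'|^2+(\theta-\tau)^2)^{3/2}},\qquad|\partial_\theta^4g(\theta,y)|\leq C\frac{|y'|^2}{|\tau|^5}\leq C .
\]
By Taylor's formula the bracket is $O(t^4)$. Integrating in $y$ completes the proof.
\end{proof}

\begin{prop}[The Reaction Reaches The Tip]\label{prop:Tip}
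If $\ell$ is small, then $0\in\supp\mu$ and $M(t)\leq Ct^3$ for all $t>0$. Moreover,
\begin{equation}\label{eq:Consequences}
\int\frac{d\mu(y)}{|\tau|}\leq C\ell^2,\qquad\Big|u(x)-\frac{t^4}6+\Phi(t)\Big|\leq C\ell\,t^4\ \text{ on }Z .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:Tip}]
Let $u_0=u(0)$, which is nonnegative. For $0<t\leq\ell$ we apply Lemma \ref{lem:Axis} at the point $(0,2t)$, where $u\geq0$. Since $tM(t)\leq\Phi(2t)$, we get
\[
M(t)\leq\frac{u_0}t+Ct^3+Ct^{3/2}M(4t).
\]
This also holds for $t\geq\ell$, because $M\leq\frac23\ell^3$. We substitute the inequality into itself once, and use $M(16t)\leq1$. The result is
\begin{equation}\label{eq:Mass}
M(t)\leq C\Big(\frac{u_0}t+t^3\Big)\quad\text{for }0<t\leq1 .
\end{equation}
Hence the right hand side in Lemma \ref{lem:Axis} is at most $C\ell(u_0+t^4)$.

Now let $x=(x',t)$ be a point of $\supp\mu$ at which $|t|$ is smallest. There $u(x)=0$ and $\Phi(t)=0$, so
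\[
u_0+\frac{t^4}6\leq C\ell\,(u_0+t^4).
\]
For small $\ell$ this forces $u_0=0$ and $t=0$. The only point of $Z$ with $t=0$ is the origin, so $0\in\supp\mu$. With $u_0=0$, \eqref{eq:Mass} gives $M(t)\leq Ct^3$, and \eqref{eq:Consequences} follows.
\end{proof}

\section{Proof of The Main Theorem}\label{sec:Proof}

So far the obstacle has been imposed only on $Z$. We now check that $u$ lies above it in a whole ball.

\begin{lem}[Positivity Outside The Cusp]\label{lem:Outside}
If $\ell$ is small, then $u>0$ in $\overline{B_{2\ell}}\setminus Z$ and in $Z\cap\{|t|\geq\frac32\ell\}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Outside}]
Let $x\in\overline{B_{2\ell}}\setminus Z$, so that $\varrho:=|x'|>|t|^{5/2}$. The function $u$ is smooth near $x$, and its derivative in the direction of $(x',0)$ is
\[
\partial_\varrho u(x)=\varrho\Big(1-\frac{t^2}{n-1}\Big)-\int\frac{(x'-y')\cdot x'}{\varrho\,|x-y|}\,d\mu(y).
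\]
The integrand is bounded by $1$. By Proposition \ref{prop:Tip}, the points with $|\tau|\leq2|x|$ contribute at most
\[
M(2|x|)\leq C(|t|^3+\varrho^3)\leq C\ell^{1/2}\varrho .
\]
The remaining points contribute a directional derivative, at $z'=x'$, of
\[
W(z'):=\int_{\{|\tau|>2|x|\}}|(z',t)-y|\,d\mu(y).
\]
This function is even in $z'$. By \eqref{eq:Consequences} its Hessian is bounded by $\int2|\tau|^{-1}d\mu\leq C\ell^2$, so $|\nabla W(x')|\leq C\ell^2\varrho$. For small $\ell$ we conclude that $\partial_\varrho u\geq\varrho/2$ throughout $\overline{B_{2\ell}}\setminus Z$. Moving from $x$ toward the axis until $Z$ is reached, and using \eqref{eq:Frostman}, we find $u(x)>0$.

For the second set, \eqref{eq:Consequences} and $u(0,\ell)\geq0$ give $\Phi(\ell)\leq\ell^4/6+C\ell^5$. Also $M\leq\frac23\ell^3$. So at the points of $Z$ with $|t|\geq\ell$,
\[
u(x)\geq\frac{t^4}6-\frac{\ell^4}6-\frac23\ell^3(|t|-\ell)-C\ell^5\geq\ell^2(|t|-\ell)^2-C\ell^5 .
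\]
This is positive for $|t|\geq\frac32\ell$ if $\ell$ is small.
\end{proof}

\begin{prop}[The Spine]\label{prop:Spine}
For small $\ell$, the function \eqref{eq:u} is a solution in $B_{2\ell}$ with $\psi=0$ and reaction $\mu$. It is positive and real analytic near $\partial B_{2\ell}$, and $\Delta u$ is discontinuous at the origin.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:Spine}]
By \eqref{eq:Frostman} and Lemma \ref{lem:Outside}, $u\geq0$ in $\overline{B_{2\ell}}$. Its zeros there, as well as $\supp\mu$, lie in $Z\cap\{|t|\leq\frac32\ell\}$, which is a compact subset of $B_{2\ell}$. This gives all the claims except the last.

By \eqref{eq:Consequences}, $N(\mu,0)\leq C\ell^2$. For a unit vector $e=(e',0)$, formula \eqref{eq:Hessian} then gives
\[
e\cdot D^2u(0)e\geq e\cdot D^2b(0)e-N(\mu,0)\geq1-C\ell^2>0 .
\]
So $\dim\ker D^2u(0)\leq1=\gamma$. Since $0\in\supp\mu$, the origin belongs to $\Sigma$, and Theorem \ref{thm:Structure} applies.
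\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
First let $n=2m-1$, so that $s=m$, and take $u$ from Proposition \ref{prop:Spine}. Since $b$ is biharmonic and $m\geq2$, the distribution $(-\Delta)^mu$ is a positive multiple of $\mu$. Also $u$ is continuous, it is nonnegative in a neighborhood of $\overline{B_{2\ell}}$, and it vanishes on $\supp\mu$. By Lemma \ref{lem:Variational}(ii), it is a minimizer in $B=B_{2\ell}$.

For $n>2m-1$, extend $u$ to be independent of the additional variables. The hypotheses of Lemma \ref{lem:Variational}(ii) continue to hold, and the Laplacian remains discontinuous at the origin.
\end{proof}

\section{Smooth Obstacles For Every Order}\label{sec:Smooth}

We return to general $s$. When the obstacle may be any smooth function, infinitely many small solutions can be placed side by side. This device goes back to the examples of Schaeffer \cite{Sc77} for the membrane. The small solutions will be the following equilibrium potentials.

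\begin{lem}[Building Block]\label{lem:Block}
Let $q$ be a positive definite quadratic form. There are a compactly supported probability measure $\nu$ and a constant $c$ such that $K*\nu+q\geq c$ in $\R^n$, with equality on $\supp\nu$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Block}]
This is Frostman's argument. The negative part of $K$ grows less than quadratically. So $K(x-y)+q(x)+q(y)$ is lower semicontinuous and at least $\frac12(q(x)+q(y))-C$. Its integral against $\nu\otimes\nu$ therefore attains a finite minimum among probability measures. Let $\nu$ be a minimizer, and put $c=\int(K*\nu+q)\,d\nu$.

Varying $\nu$ toward normalized Lebesgue measure on a ball shows that the mean of $K*\nu+q$ over every ball is at least $c$. Since $K*\nu$ is superharmonic, $K*\nu+q\geq c$ everywhere. Equality then holds $\nu$-almost everywhere, and by lower semicontinuity on all of $\supp\nu$. The support is compact because $K*\nu+q\to\infty$ at infinity.
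\end{proof}

For $\lambda>0$ let $\nu^\lambda(S):=\lambda^\gamma\nu(S/\lambda)$. Then $K*\nu^\lambda(x)=\lambda^2K*\nu(x/\lambda)$, up to the additive constant $-\lambda^2\log\lambda$ when $\gamma=2$. Hence $\nu^\lambda$ satisfies the same two conditions, with the same $q$ and with a constant that tends to $0$ as $\lambda\to0$. Its mass and the size of its support also tend to $0$, while $N(\nu^\lambda,x)=N(\nu,x/\lambda)$.

\begin{proof}[Proof of Theorem \ref{thm:Sharp}]
One construction serves for both parts. For (i), let $L$ be the given subspace and $F\subset L$ the given set. For (ii), let $L=\R^n$ and $F=\{0\}$. In both cases put $q_0(x)=\frac12|\Pi_{L^\perp}x|^2$.

Choose a bounded sequence of distinct points $z_j\in L\setminus F$ whose set of accumulation points is $F$. Choose radii $r_j\leq\frac12\dist(z_j,F)$ such that the balls $B_{r_j}(z_j)$ are disjoint. Let $\chi_j\in C_c^\infty(B_{r_j}(z_j))$ satisfy $0\leq\chi_j\leq1$, with $\chi_j=1$ on $B_{r_j/2}(z_j)$.

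For $\ep_j>0$ and $\lambda_j>0$, apply Lemma \ref{lem:Block} to $q_0+\frac{\ep_j}2|x|^2$, rescale the resulting measure $\nu_j$ by $\lambda_j$, and translate it by $z_j$. Call the new measure $\mu_j$, and put $U_j=K*\mu_j$. Since $q_0(x-z_j)=q_0(x)$, there is a constant $c_j$ such that
\[
v_j:=U_j+q_0+\tfrac{\ep_j}2|x-z_j|^2-c_j\geq0,\qquad v_j=0\ \text{ on }\supp\mu_j .
\]
Define
\[
\phi_j:=\chi_j\big(c_j-\tfrac{\ep_j}2|x-z_j|^2\big)+(1-\chi_j)U_j .
\]
As $\lambda_j\to0$, we have $c_j\to0$ and $(1-\chi_j)U_j\to0$ in $C^\infty_{loc}(\R^n)$. So if we take first $\ep_j$ and then $\lambda_j$ small enough, we obtain
\[
\supp\mu_j\subset B_{r_j/2}(z_j),\qquad\mu_j(\R^n)\leq2^{-j},\qquad\|\phi_j\|_{C^j(B_j(0))}\leq2^{-j}.
\]
Let
\[
\mu:=\sum_j\mu_j,\qquad u:=K*\mu,\qquad\psi:=-q_0+\sum_j\phi_j .
\]
Then $\psi\in C^\infty(\R^n)$, and
\begin{equation}\label{eq:Glued}
v=u-\psi=\Big(1-\sum_j\chi_j\Big)q_0+\sum_j\chi_jv_j\geq0 .
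\end{equation}
This function vanishes on $\supp\mu=F\cup\bigcup_j\supp\mu_j$. So $u$ is a solution.

In case (i), let $x_0\in F$. The affine space $x_0+L^\perp$ meets none of the balls $B_{r_j}(z_j)$, so $v=q_0$ on it. Hence $D^2v(x_0)$ is positive definite on $L^\perp$, and its kernel has dimension at most $k$. Thus $x_0\in\Sigma$. The last claim of (i) follows by choosing $F$ with positive $k$-dimensional measure.

In case (ii), we may assume that $\omega(r)\geq r$. By Lemma \ref{lem:Trace}, $N(\nu_j,\cdot)$ is bounded. It is positive at $0$ and tends to $0$ at infinity, so there is a point $a_j$ with
\[
\delta_j:=N(\nu_j,0)-N(\nu_j,a_j)>0 .
\]
We decrease $\lambda_j$ until $\lambda_j|a_j|<r_j/2$ and $\omega(\lambda_j|a_j|)\leq\delta_j/j$. Since $v=v_j$ in $B_{r_j/2}(z_j)$, formula \eqref{eq:Hessian} gives
\[
\Delta v(z_j+\lambda_ja_j)-\Delta v(z_j)=(n-\gamma)\delta_j\geq(n-\gamma)\,j\,\omega(\lambda_j|a_j|).
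\]
As $\Delta\psi$ is locally Lipschitz, this proves (ii).
\end{proof}

\section{Applications and Open Problems}\label{sec:Applications}

We close with two consequences of the constructions, and two questions which they leave open.\\

\noindent\textbf{Clamped plates.} The examples of Theorem \ref{thm:Sharp} can be given zero boundary data when $s=m$ is an integer. Take a ball $\Omega$ containing $\supp\mu$, and let $g$ be the $m$-harmonic function with the same Dirichlet data as $u$ on $\partial\Omega$. Let $\zeta\geq0$ be smooth, equal to $0$ near $\supp\mu$ and to $1$ near $\partial\Omega$. By Lemma \ref{lem:Variational}(ii), $u-g\in H_0^m(\Omega)$ is the minimizer for the obstacle $\psi-g-\zeta$. This obstacle is smooth, and it is negative on $\partial\Omega$.\\

\noindent\textbf{Thin obstacles.} Take $n=2$ in Proposition \ref{prop:Spine}. Regard $\mu$ as a measure on a plane in $\R^3$, and extend $b$ to be constant in the normal direction. Formula \eqref{eq:u} then defines a function on $\R^3$ with $\Delta^2u=8\pi\mu$. It is nonnegative on a disc in the plane and vanishes on $\supp\mu$. So solutions of the biharmonic problem with a zero thin obstacle in $\R^3$, a problem of the type studied in \cite{Sch84}, need not be $C^2$ either.\\

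\noindent\textbf{Analytic obstacles.} Section \ref{sec:Cusp} relies on the identity $\frac{d^2}{dt^2}|t|=2\delta_0$, and so it needs $2s-1$ to be an integer. For other orders our examples have obstacles which are only $C^\infty$. We do not know whether analytic ones exist. For the plate, the zero obstacle examples of Theorem \ref{thm:Main} are discontinuous along a subspace of dimension $n-3$. Smooth obstacles allow dimension $n-2$, and we do not know if this can be reached with analytic data.\\

\noindent\textbf{Generic regularity.} The example of Theorem \ref{thm:Main} was found by tuning one parameter. It is natural to ask whether solutions of \eqref{eq:Plate} in $\R^3$ are $C^2$ for generic data.

\section{Appendix-- Minimizers And Solutions}\label{sec:Appendix}

For completeness we record the standard link between the two formulations of the problem.

\begin{lem}\label{lem:Variational}
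Let $s=m\geq2$ be an integer, let $n\geq2m-1$, and let $\psi\in C^2(\Omega)$.
\begin{itemize}
\item[(i)] If $u\in H^m(\Omega)$, $u\geq\psi$, minimizes $\int_\Omega|D^mw|^2$ among all $w\geq\psi$ with $w-u\in H_0^m(\Omega)$, then $u$ has a representative which is a solution.
\item[(ii)] Let $u\geq\psi$ be continuous in $\Omega$, and let $(-\Delta)^mu$ be a nonnegative measure carried by $\{u=\psi\}$. Then $u\in H^m_{loc}(\Omega)$, and $u$ is a minimizer in every ball $B\subset\subset\Omega$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Variational}]
Let $\kappa>0$ be the constant for which $(-\Delta)^mK=\kappa\delta_0$, and put $\mu=\kappa^{-1}(-\Delta)^mu$.

(i) Upward variations show that $\mu\geq0$. By Weyl's lemma, $u-K*\mu_B$ agrees almost everywhere in $B$ with a smooth function. We take the representative of $u$ defined by this decomposition. It is lower semicontinuous, and it is the limit of its means over small balls, so $u\geq\psi$ everywhere. On the open set $\{u>\psi\}$ variations of both signs are admissible, so $\mu$ vanishes there.

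(ii) Weyl's lemma shows in the same way that $u$ is a solution. On bounded sets, the Bessel kernel of order $2m$ is at most $C|x|^{-\gamma}$. So Lemma \ref{lem:Trace} gives $\mu_B\in H^{-m}(\R^n)$ for every ball $B\subset\subset\Omega$, and hence $u\in H^m_{loc}(\Omega)$.

Let $w$ be a competitor in $B$. Extend $\phi=w-u$ by zero, so that $\phi\geq\psi-u$ almost everywhere in $\Omega$. Its mollifications satisfy $\phi_\delta\geq-o(1)$ uniformly on $\supp\mu$, because $\psi-u$ is continuous and vanishes there. They are supported in a fixed compact subset of $\Omega$. Therefore
\[
\int D^mu\cdot D^m\phi\,dx=\lim_{\delta\to0}\kappa\int\phi_\delta\,d\mu\geq0,
\]
and the energy of $w$ is at least that of $u$.
\end{proof}

\end{document}
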